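\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\fg{\mathfrak g}\def\fc{\mathfrak c}\def\fe{\mathfrak e}\def\fso{\mathfrak{so}}
\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Sixteen-dimensional quadratic forms in $I^3$}
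\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Quadratic forms with trivial discriminant and Clifford invariant were classified by Pfister up to dimension twelve, and by Rost in dimension fourteen. We classify them in dimension sixteen, up to an extension of odd degree at most $135$: they are the transfers, from quadratic \'etale algebras, of the eight-dimensional forms with trivial discriminant whose Clifford invariant comes from the base field. The proof uses a Cartan subspace of the half-spin representation inside $\fe_8$. We deduce explicit bounds for their Pfister numbers, and we show that the same description fails in all higher dimensions divisible by four.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a field $K$ of characteristic different from two, the quadratic forms of even dimension with trivial discriminant and Clifford invariant make up the ideal $I^3K$ of the Witt ring \cite{merk81}. This ideal is additively generated by the $3$-fold Pfister forms, but that says very little about its elements of a given dimension. In small dimensions they can be written down. Pfister did so in 1966 up to dimension twelve \cite{pfister}, and Rost in the late nineties in dimension fourteen \cite{rost}: a form of dimension fourteen in $I^3K$ is similar to the transfer, from a quadratic \'etale algebra, of the pure part of a $3$-fold Pfister form.

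\smallskip
In dimension sixteen the problem has remained open, and there were reasons to think that it has no answer of this kind. Rost's method requires an open orbit in a projectivized half-spin representation, and for $\Spin_{16}$ there is none. The essential dimension jumps from $7$ for $\Spin_{14}$ to $24$ for $\Spin_{16}$ \cite{brv,cm}. Merkurjev has conjectured that these forms admit no rational parametrization \cite{merk19}.

\smallskip
Our purpose is to solve the problem up to extensions of odd degree. Such extensions affect neither isotropy nor isometry, by Springer's theorem. The main result is Theorem \ref{main}, which reads as follows.

\begin{quote}\itshape
A form $q$ of dimension sixteen lies in $I^3K$ if and only if, over some separable extension $K'$ of odd degree at most $135$, it is the transfer from a quadratic \'etale $K'$-algebra of an eight-dimensional form with trivial discriminant, whose Clifford invariant is extended from $K'$.
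\end{quote}

The eight-dimensional forms that occur can in turn all be constructed from Pfister forms, by four successive choices none of which is obstructed (Theorem \ref{recipe}). In particular the classification is complete over every field without extensions of odd degree.

\smallskip
What replaces the open orbit is the $\ZZ_2$-grading $\fe_8=\fso_{16}\oplus\Delta$, where $\Delta$ is a half-spin representation. The argument runs as follows.
\begin{itemize}
\item Twist the grading by $q$, and choose a general spinor with coordinates in $K$. It lies in a Cartan subspace defined over $K$.
\item This subspace is fixed pointwise by a twisted form of $(\ZZ/2)^8$ in the half-spin group. Exactly $135$ elements of this group act on the space of $q$ with two orthogonal eigenspaces of dimension eight.
\item Since $135$ is odd, one of these elements is defined over an extension of odd degree. It makes $q$ a transfer.
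\item Because this element lives in the half-spin group, and not only in the adjoint group, the transferred form has trivial discriminant.
\end{itemize}

\smallskip
The table places the result among the earlier ones. We write $s_*$ for the transfer, and $\Pf$ for the least number of scalar multiples of $3$-fold Pfister forms adding up to a given Witt class.
$$\begin{array}{c|l|c|l}
\text{dimension}&\text{forms in }I^3&\Pf\le&\\ \hline\hline
8&\text{similar to a Pfister form}&1&\text{\cite{pfister}}\\
10&\text{isotropic}&1&\text{\cite{pfister}}\\
12&\text{a binary form times an Albert form}&2&\text{\cite{pfister}}\\
14&\text{similar to }s_*\pi'&3&\text{\cite{rost,ht}}\\
16&s_*\varphi\text{ with }\varphi\in I^2,\text{ over }K'&14\text{ over }K'&\S\S\ \ref{sec16},\ \ref{secpencil},\ \ref{secpf}\\
20,24,28,\ldots&\text{in general not }s_*\varphi\text{ with }\varphi\in I^2&&\S\ \ref{sechigh}
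\end{array}$$
Without extending the field, we obtain $\Pf(q)<2\cdot 10^8$ for every form $q$ of dimension sixteen in $I^3K$ (Theorem \ref{pfister}). This is certainly far too large, but we know of no previous explicit bound. Theorem \ref{higher} shows that sixteen is the last multiple of four in which our description holds.

We do not know whether the extension $K'/K$ can be avoided. For this reason Merkurjev's conjecture is not decided here.

\bigskip\noindent{\it Relation to previous work}.
The most precise results known to us in dimension sixteen are negative ones. Chernousov and Merkurjev \cite{cm} showed that the generic form has no four-dimensional subform of trivial discriminant. Karpenko \cite{karp16} gave another proof, computed the indexes of the orthogonal Grassmannians of this form, and proved that its Pfister number is at least four. Brosnan, Reichstein and Vistoli \cite{brv} proved that Pfister numbers grow at least exponentially with the dimension; Section \ref{sechigh} uses their method. For the rationality problem up to dimension fourteen, see \cite{merk19,rs}.

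The idea of reading the structure of torsors from stabilizers of spinors is Rost's; it is developed by Garibaldi in \cite{gar}, together with its variant up to extensions of degree prime to $p$. Cartan subspaces come from Vinberg's theory \cite{vinberg}. The generic stabilizer $(\ZZ/2)^8$ is well known: Garibaldi and Guralnick \cite{gg} obtain it from $E_8$ in the way recalled below, and Thorne \cite{thorne} identifies it with the $2$-torsion of the Jacobian of a genus four curve. What we add is the use of its $135$ distinguished elements, and the computation of the discriminant. The descent lemmas of Section \ref{secpencil} follow Elman and Lam \cite{el}. The degree reduction in the Appendix is the one used by Bass and Tate \cite{bt} in Milnor $K$-theory.

\section{Preliminaries}

All fields have characteristic different from two, and $K_s$ is a separable closure of $K$. Quadratic forms are nondegenerate, and $b$ denotes the bilinear form with $q(v)=b(v,v)$. We let $\pf{a_1,\ldots,a_n}=\bigotimes_i\qf{1,-a_i}$. The pure part $\pi'$ of a Pfister form $\pi$ is defined by $\pi=\qf{1}\perp\pi'$. A form of dimension divisible by four lies in $I^2K$ exactly when its determinant is a square. The Clifford invariant $c:I^2K\to\Br_2(K)$ is additive and is unchanged by scaling. Its kernel is $I^3K$ by Merkurjev's theorem \cite{merk81}. We refer to \cite{lam,scharlau} for the other standard facts.

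For $\lambda\in K^*$ we let $L=K[\sqrt\lambda]$ be the \'etale algebra $K[X]/(X^2-\lambda)$, and $\delta$ the class of $X$. If $\lambda$ is a square then $L\simeq K\times K$, and a form over $L$ is a pair of forms over $K$ of the same dimension. The linear form $s=s_L:L\to K$ is defined by $s(1)=0$ and $s(\delta)=1$. The transfer of a form $\varphi$ over $L$ is the form $s_*\varphi=s\circ\varphi$ over $K$. It has the following properties.
\begin{enumerate}
\item[(T1)] $s_*(\rho_L\otimes\varphi)\simeq\rho\otimes s_*\varphi$ for $\rho$ a form over $K$. The plane $s_*\qf{1}$ is hyperbolic, and $\det s_*\qf{a}=-N_{L/K}(a)$.
\item[(T2)] $\pf{\lambda}\otimes s_*\varphi$ is hyperbolic, because $\lambda$ is a square in $L$.
\item[(T3)] $s_*(I^nL)\subset I^nK$, and $c(s_*\varphi)=\cor_{L/K}c(\varphi)$ for $\varphi\in I^2L$. The kernel of $\cor_{L/K}$ on $\Br_2(L)$ is the image of $\Br_2(K)$. See \cite{arason}.
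\end{enumerate}

\begin{definition}
A form over $K$, of dimension divisible by four, is \emph{of transfer type} if it is isometric to $s_*\varphi$ for some $\lambda\in K^*$ and some form $\varphi$ over $L=K[\sqrt\lambda]$ with trivial discriminant.
\end{definition}

By (T3), such a form lies in $I^3K$ if and only if $c(\varphi)$ is extended from $K$. Transfers are recognized by means of self-adjoint operators.

\begin{lemma}\label{operator}
Let $(V,q)$ be a quadratic space, and $g$ a self-adjoint endomorphism with $g^2=\lambda\in K^*$. Let $\delta\in L$ act on $V$ by $g$, and suppose that $V$ is a free $L$-module. Then
$$\varphi(v)=b(gv,v)+\delta\, q(v)$$
is a quadratic form over $L$, and $s_*\varphi=q$. Moreover, let $\ell\in K_s$ be a square root of $\lambda$, let $F=K(\ell)$, and let $V_\ell\subset V_F$ be the $\ell$-eigenspace of $g$. The form deduced from $\varphi$ by the map $L\to F$, $\delta\mapsto\ell$, is isometric to $2\ell\cdot q_F|_{V_\ell}$.
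\end{lemma}

\begin{proof}
The pairing $B(u,v)=b(gu,v)+\delta b(u,v)$ is symmetric and satisfies $B(gu,v)=\delta B(u,v)$. So it is $L$-bilinear. It is nondegenerate because $s\circ B=b$. The self-adjoint projector $p=(1+g/\ell)/2$ identifies $V\otimes_LF$ with $V_\ell$, and
$$2\ell\, q(pv)=2\ell\, b(pv,v)=b(gv,v)+\ell\, q(v). \qedhere$$
\end{proof}

In Sections \ref{secpencil} and \ref{secpf} we will use Rost's theorem, in the following form \cite{rost}, \cite[\S 21]{gar}.

\begin{theorem}[Rost]\label{rost}
Every form of dimension $14$ in $I^3K$ is similar to $s_{M*}\pi'$, for some $M=K[\sqrt\mu]$ and some $3$-fold Pfister form $\pi$ over $M$.
\end{theorem}

\section{A toy case}

Up to dimension twelve, the split algebra $K\times K$ is all we need.

\begin{prop}\label{toy}
Every form of dimension $4$, $8$ or $12$ in $I^3K$ is of transfer type.
\end{prop}

\begin{proof}
By \cite{pfister}, such a form is $\pf{a}\otimes\alpha$, where $\alpha$ has trivial discriminant and dimension $2$, $4$ or $6$. For $\lambda=1$ we have $s_*(\varphi_1,\varphi_2)=2\varphi_1\perp-2\varphi_2$. So we can take $\varphi=(2\alpha,2a\alpha)$.
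\end{proof}

Rescaling the two copies of $\alpha$ independently, we get a pencil of forms in $I^3K$ that contains a hyperbolic one. In dimension sixteen we will again find a pencil. It will be parametrized by a quadratic algebra that need not split, and the role of the hyperbolic member will be played by one of Rost's forms.

\section{Sixteen-dimensional forms and half-spinors}\label{sec16}

\subsection{The grading}
Let $G_0$ be the split group of type $E_8$ over $K$. Its subsystem subgroup $H_0$ of type $D_8$ is a half-spin group:
$$H_0=\Spin_{16}/\qf{z},$$
where $z$ is a central element of order two that maps to $-1\in\SO_{16}$. The center of $H_0$ is generated by an involution $\theta$. The centralizer of $\theta$ in $G_0$ is connected \cite{steinberg}, and it equals $H_0$. See \cite[\S 4]{gg} for this setting.

Twist $G_0$ and $H_0$ by a cocycle with values in $H_0$, acting by conjugation. We obtain a group $G$ of type $E_8$ and an involution $\theta\in G(K)$ with centralizer $H$. The eigenspaces of $\theta$ give a grading defined over $K$,
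$$\fg=\fg_0\oplus\fg_1,\qquad \fg_0=\Lie H,\qquad\dim\fg_0=120,\qquad\dim\fg_1=128.$$
A form $q$ of dimension sixteen in $I^3K$ comes from a cocycle with values in $\Spin_{16}$. Twisting by its image in $H_0$ gives $H=\Spin(q)/\qf{z}$ and $\fg_0=\fso(q)$. Then $\fg_1$ is a half-spin representation of $\Spin(q)$.

\subsection{A Cartan subspace}
We first work over an algebraic closure $\bar K$. The character and cocharacter lattices of a maximal torus $S$ of $G_{\bar K}$ both identify with the root lattice $\Lambda$ of $E_8$. The group $S[2]$ identifies with $\Lambda/2\Lambda$, and the class of $\nu\in\Lambda$ acts on the root space $\fg_\alpha$ by $(-1)^{(\alpha,\nu)}$.

The Weyl group has two orbits of nonzero classes in $\Lambda/2\Lambda$. One consists of the $120$ classes of roots, and the other of the $135$ classes of vectors of norm four. The roots with $(\alpha,\nu)$ even form a subsystem of type $E_7+A_1$ in the first case, and of type $D_8$ in the second. We record their numbers:
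\begin{equation}\label{classes}
\begin{array}{c|c|c}
(\nu,\nu)&\text{number of classes}&\text{positive roots with }(\alpha,\nu)\text{ even}\\ \hline
2&120&64\\
4&135&56
\end{array}
\end{equation}
So $G_{\bar K}$ has two conjugacy classes of involutions, whose fixed spaces in $\fg$ have dimensions $136$ and $120$.

A Chevalley involution of $G_{\bar K}$ is inner. It inverts a maximal torus and exchanges opposite root spaces, so its fixed space has dimension $120$. It is therefore conjugate to $\theta$. Hence we may choose $S$ so that $\theta$ acts on it by inversion. Put $\fc=\Lie S$, and choose root vectors $e_\alpha$. Over $\bar K$ we have
\begin{equation}\label{roots}
\fg_0=\bigoplus_{\alpha>0}\bar K(e_\alpha+\theta e_\alpha),\qquad
\fg_1=\fc\oplus\bigoplus_{\alpha>0}\bar K(e_\alpha-\theta e_\alpha).
\end{equation}
Thus $\fc$ is a Cartan subspace of $\fg_1$.

\begin{lemma}\label{torus}
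If $K$ is infinite, then $G$ contains a maximal torus defined over $K$ on which $\theta$ acts by inversion.
\end{lemma}

\begin{proof}
The roots are primitive vectors of $\Lambda$, so their differentials $d\alpha$ are nonzero in every characteristic. Let $\fc^\circ\subset\fc$ be the dense open subset where none of them vanishes. For $x\in\fc^\circ$ we have
$$[x,e_\alpha+\theta e_\alpha]=d\alpha(x)(e_\alpha-\theta e_\alpha).$$
By \eqref{roots}, the action map $H_{\bar K}\times\fc^\circ\to\fg_1\otimes\bar K$ has surjective differential at $(1,x)$. So its image contains a dense open set. Since $K$ is infinite, this set contains a vector $x$ of the $K$-vector space $\fg_1$. Conjugating $S$ by an element of $H(\bar K)$, we may assume that $x\in\fc^\circ$. The conjugate torus is still inverted by $\theta$.

The scheme-theoretic centralizer of $x$ in $G$ is defined over $K$. Over $\bar K$ it contains $S$, and its Lie algebra is $\ker(\operatorname{ad}x)=\fc$. So it is smooth with identity component $S$, and $S$ is defined over $K$.
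\end{proof}

\subsection{The $135$ involutions}

\begin{prop}\label{involution}
Suppose that $K$ is infinite. There exist a separable extension $K'/K$ of odd degree at most $135$, and an involution $t\in H(K')$ whose fixed space in $\fg_0\otimes K'$ has dimension $56$.
\end{prop}

\begin{proof}
Let $S$ be the torus of Lemma \ref{torus}. Since $\theta$ inverts $S$, it commutes with the finite \'etale group $S[2]$. Hence $S[2]\subset H$. An element $t\in S[2](K_s)$ acts on $e_\alpha+\theta e_\alpha$ by $\alpha(t)=\alpha(t)^{-1}$. By \eqref{classes} and \eqref{roots}, exactly $135$ elements of $S[2](K_s)$ have a fixed space of dimension $56$ in $\fg_0$. They form a set that is stable under $\Gal(K_s/K)$. Since this set has odd cardinality, one of the Galois orbits in it has odd cardinality. Take $t$ in that orbit, and let $K'$ be its field of definition.
\end{proof}

\subsection{From involutions to transfers}
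Let now $(V,q)$ have dimension sixteen and trivial discriminant. The center of $\Spin(q)$ is $\{\pm1,\pm z\}$, where $\pm z$ map to $-1\in\SO(q)$. Let $H=\Spin(q)/\qf{z}$. By Hilbert's Theorem 90, the image in $\PGO^+(q)(K)$ of an element of $H(K)$ is represented by a similitude of $(V,q)$ defined over $K$.

\begin{prop}\label{transfer}
Let $t\in H(K)$ be an involution whose fixed space in $\fso(q)$ has dimension $56$, and let $g$ be a similitude representing its image. Then $g$ satisfies the hypotheses of Lemma \ref{operator}, and the resulting form $\varphi$ has trivial discriminant. In particular $q$ is of transfer type.
\end{prop}

\begin{proof}
Since $t^2=1$, we have $g^2=\lambda$ for some $\lambda\in K^*$. Let $\ell\in K_s$ be either square root of $\lambda$, and let $F=K(\ell)$. Then $r=g/\ell$ is an involution of $V_F$ and a similitude of $q_F$. So its multiplier is $\pm1$.

If the multiplier were $-1$, the two eigenspaces of $r$ would be totally isotropic. The centralizer of $r$ in $\fso(q_F)$ would then be $\mathfrak{gl}_8$, of dimension $64$. So $r$ is an isometry. It is self-adjoint because $r^2=1$, and therefore $g$ is self-adjoint too. If its eigenspaces have dimensions $a$ and $16-a$, then its centralizer has dimension
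$$\binom a2+\binom{16-a}2=56+(a-8)^2.$$
Hence $a=8$, and $V$ is free of rank eight over $L=K[\sqrt\lambda]$.

It remains to compute the discriminant. Let $v_1,\ldots,v_8$ be an orthogonal basis of $V_\ell$ over $F$, and put $D=q(v_1)\cdots q(v_8)$. By Lemma \ref{operator}, the determinant of $\varphi\otimes_LF$ is $D$ modulo squares. We must show that $\sqrt D\in F$.

Consider $\omega=v_1\cdots v_8$ in the even Clifford algebra of $q_F$. The element $\omega/\sqrt D$ belongs to $\Spin(q)(K_s)$. It acts on $V\otimes K_s$ by $-1$ on $V_\ell$ and by $1$ on the orthogonal complement, that is, as $-r$. So it has the same image as $t$ in $\PGO^+(q)$. The preimage of $t$ in $\Spin(q)(K_s)$ is therefore a pair
$$\{y,zy\},\qquad\text{with}\quad y=\pm\omega/\sqrt D.$$
This pair is stable under $\Gal(K_s/F)$, because $t$ is defined over $K$. On the other hand $\omega$ is defined over $F$, so an element of $\Gal(K_s/F)$ sends $y$ to $y$ or to $-y$. Since $z\ne-1$, the element $-y$ does not belong to the pair. So $y$ is Galois invariant, and $\sqrt D\in F$.

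This holds for both choices of $\ell$. Hence $\det\varphi$ is a square in $L$, whether or not $L$ is a field.
\end{proof}

\subsection{The classification}

\begin{theorem}\label{main}
Let $q$ be a quadratic form of dimension sixteen over $K$. The following are equivalent.
\begin{enumerate}
\item The form $q$ lies in $I^3K$.
\item There exist a separable extension $K'/K$ of odd degree at most $135$, an algebra $L=K'[\sqrt\lambda]$, and an eight-dimensional form $\varphi$ over $L$, such that $q_{K'}\simeq s_*\varphi$, the discriminant of $\varphi$ is trivial, and $c(\varphi)$ is extended from $K'$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). If $K$ is finite, then $q$ is hyperbolic and we take $\varphi$ hyperbolic. If $K$ is infinite, apply Proposition \ref{involution} to $H=\Spin(q)/\qf{z}$, and then Proposition \ref{transfer} over $K'$. We get $q_{K'}\simeq s_*\varphi$ with $\varphi\in I^2L$. By (T3) we have $\cor c(\varphi)=c(q_{K'})=0$, so $c(\varphi)$ is extended from $K'$.

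Assume (2). By (T3), the discriminant and the Clifford invariant of $q$ are trivial over $K'$. Square classes and $\Br_2$ inject under extensions of odd degree. So these invariants are trivial over $K$.
\end{proof}

Proposition \ref{involution} does not require the cocycle to lift to $\Spin_{16}$. This gives a version of the theorem for algebras with involution; see \cite{kmrt} for the terminology.

\begin{coro}
Let $(A,\sigma)$ be a central simple $K$-algebra of degree sixteen with an orthogonal involution. Suppose that the discriminant of $\sigma$ is trivial, and that one component of its Clifford algebra is split. Then, after a separable extension of odd degree at most $135$, the algebra $A$ contains a symmetric element $g$ with nonzero scalar square $\lambda$ and the following property. The centralizer of $g$ has degree eight over $K[\sqrt\lambda]$, and $\sigma$ restricts to an involution of trivial discriminant on it.
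\end{coro}

\begin{proof}
If $K$ is finite, then $A$ is split and Theorem \ref{main} applies. Suppose that $K$ is infinite. The hypothesis means that $(A,\sigma)$ is obtained from the split hyperbolic algebra by twisting with a cocycle in $H_0$ \cite{gar16}. Replace $K$ by the field $K'$ of Proposition \ref{involution}, and let $g\in A$ be a similitude representing the image of $t$. Over the function field of the Severi--Brauer variety of $A$, the involution $\sigma$ is adjoint to a quadratic form, and Proposition \ref{transfer} applies to $g$. This function field is a regular extension of $K$, so all the conclusions descend.
\end{proof}

\section{Pencils through Rost's forms}\label{secpencil}

Theorem \ref{main} imposes a condition on the Clifford invariant of $\varphi$. We now construct all the forms that satisfy it. The point is that, when it holds, the whole pencil of forms $s_*(x\varphi)$, $x\in L^*$, lies in $I^3$, and this pencil has isotropic members.

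\subsection{Two descent lemmas}

\begin{lemma}\label{descent1}
Let $L=K[\sqrt\lambda]$, and let $\vartheta$ be a form of even dimension over $K$. Then $\vartheta\simeq s_{L*}\psi$ for some form $\psi$ over $L$ if and only if $\pf{\lambda}\otimes\vartheta$ is hyperbolic.
\end{lemma}

\begin{proof}
The condition is necessary by (T2). If $\lambda$ is a square, every form of even dimension is a transfer. So assume that $L$ is a field. By induction and (T2), it is enough to find a nondegenerate plane in $\vartheta$ that is a transfer.

If $\vartheta$ is isotropic, take a hyperbolic plane. Otherwise, since $\pf{\lambda}\otimes\vartheta$ is isotropic, there are nonzero vectors $u,v$ with $\vartheta(u)=\lambda\vartheta(v)$. They are independent, because $\lambda$ is not a square. On the plane that they span, the map $v\mapsto u$, $u\mapsto\lambda v$ is self-adjoint with square $\lambda$. Lemma \ref{operator} shows that this plane is a transfer.
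\end{proof}

We recall a standard property of Pfister forms \cite[Theorem X.1.10]{lam}. Let $\tau$ and $\gamma$ be Pfister forms, and let $-a\neq 0$ be a value of $\tau\otimes\gamma'$. Then
\begin{equation}\label{slot}
\tau\otimes\gamma\simeq\tau\otimes\pf{a}\otimes\gamma_1\qquad\text{for some Pfister form }\gamma_1.
\end{equation}

\begin{lemma}\label{descent2}
Let $M=K[\sqrt\mu]$, let $\pi$ be a $3$-fold Pfister form over $M$, and let $\lambda\in K^*$. Then $\pf{\lambda}\otimes s_{M*}\pi'$ is hyperbolic if and only if $\pf{\lambda}\otimes\pi\simeq\pf{\lambda}\otimes\rho_M$ for some $3$-fold Pfister form $\rho$ over $K$.
\end{lemma}

\begin{proof}
Put $\Pi=\pf{\lambda}\otimes\pi$. By (T1), the Witt class of $\pf{\lambda}\otimes s_{M*}\pi'$ is that of $s_{M*}\Pi$, and it vanishes if $\Pi$ is extended from $K$. Conversely, suppose that it vanishes. If $M=K\times K$, we can take for $\rho$ either component of $\pi$. So assume that $M$ is a field.

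Suppose that for some $j$ with $0\le j<3$ we have written $\Pi\simeq\tau_M\otimes\gamma$, where $\tau=\pf{\lambda,a_1,\ldots,a_j}$ with $a_i\in K^*$, and $\gamma$ is a $(3-j)$-fold Pfister form over $M$. In the Witt ring,
$$s_{M*}(\tau_M\otimes\gamma')=s_{M*}\Pi-\tau\otimes s_{M*}\qf{1}=0.$$
The kernel of $s_M$ is $K$, so $\tau_M\otimes\gamma'$ takes a value in $K$ on some nonzero vector. If that value is zero, the form is universal. In both cases it represents some $-a_{j+1}\in K^*$. By \eqref{slot} we can pass from $j$ to $j+1$. After three steps we obtain $\rho=\pf{a_1,a_2,a_3}$.
\end{proof}

\subsection{The construction}
Consider the following four choices.
\begin{enumerate}
\item Choose $\lambda,\mu\in K^*$ and a $3$-fold Pfister form $\rho$ over $K$. Put $L=K[\sqrt\lambda]$ and $M=K[\sqrt\mu]$.
\item Choose a $3$-fold Pfister form $\pi$ over $M$ with $\pf{\lambda}\otimes\pi\simeq\pf{\lambda}\otimes\rho_M$.
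\item Choose a seven-dimensional form $\psi$ over $L$ with $s_{L*}\psi\simeq s_{M*}\pi'$.
\item Choose $x\in L^*$, and put
$$q=s_{L*}\big(x\cdot(\qf{\det\psi}\perp\psi)\big).$$
\end{enumerate}
The second choice is explicit. By \eqref{slot} and Witt cancellation, the admissible $\pi$ are the forms $\pf{a_1,a_2,a_3}$ in which each $-a_j$ is an arbitrary invertible value of the orthogonal complement of $\pf{\lambda,a_1,\ldots,a_{j-1}}$ in $\pf{\lambda}\otimes\rho_M$. The third choice is always possible by Lemmas \ref{descent2} and \ref{descent1}, and the proof of Lemma \ref{descent1} carries it out one plane at a time.

\begin{theorem}\label{recipe}
The forms $q$ obtained in this way are exactly the sixteen-dimensional forms of transfer type in $I^3K$. Consequently, every form of dimension sixteen in $I^3K$ is obtained in this way over an extension of odd degree at most $135$.
\end{theorem}

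\begin{proof}
Let $q$ be given by the construction. Put $\vartheta=s_{L*}\psi$ and $\varphi_0=\qf{\det\psi}\perp\psi$. The form $\varphi_0$ has trivial discriminant, so $q$ is of transfer type. The form $\vartheta$ is Witt equivalent to $s_{M*}\pi$, so it lies in $I^3K$. By (T1), its discriminant is $N_{L/K}(\det\psi)$, which is therefore a square. By Hilbert's Theorem 90, $\det\psi\in K^*L^{*2}$. Hence $s_{L*}\qf{\det\psi}$ is hyperbolic, and $s_{L*}\varphi_0$ is Witt equivalent to $\vartheta$. We deduce from (T3) that
$$c(q)=\cor c(x\varphi_0)=\cor c(\varphi_0)=c(\vartheta)=0,$$
so that $q\in I^3K$.

Conversely, let $q=s_{L*}\varphi\in I^3K$, with $\varphi$ of dimension eight and trivial discriminant. Write $\varphi=x_1(\qf{1}\perp\psi_1)$, so that $\det\psi_1=1$. The fourteen-dimensional form $s_{L*}\psi_1$ is Witt equivalent to $s_{L*}(x_1\varphi)$. By (T3), the latter lies in $I^2K$ and has the same Clifford invariant as $q$. So $s_{L*}\psi_1\in I^3K$. By Theorem \ref{rost}, there are $e\in K^*$, an algebra $M$ and a Pfister form $\pi$ such that $\psi=e\psi_1$ satisfies $s_{L*}\psi\simeq s_{M*}\pi'$. Property (T2) and Lemma \ref{descent2} provide $\rho$. Finally $\det\psi=e$, and $\varphi\simeq ex_1(\qf{e}\perp\psi)$.

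The last assertion follows from Theorem \ref{main}.
\end{proof}

\section{Pfister numbers}\label{secpf}

For $w\in I^3K$, let $\Pf(w)$ be the least $N$ such that $w$ is a sum, in the Witt ring, of $N$ scalar multiples of $3$-fold Pfister forms. This number is subadditive and is unchanged by scaling. We need two estimates on transfers, whose proofs are postponed to the Appendix.

\begin{lemma}\label{pfquad}
Let $\pi$ be a $3$-fold Pfister form over $L=K[\sqrt\lambda]$, and let $e\in L^*$. Then $\Pf(s_*\pi)\le3$ and $\Pf(s_*(e\pi))\le4$.
\end{lemma}

\begin{lemma}\label{pfgen}
Let $E/K$ be a simple extension of degree $d$, and $r:E\to K$ a nonzero linear form. If $\gamma$ is a scalar multiple of a $3$-fold Pfister form over $E$, then $\Pf(r_*\gamma)\le d^{10/3}$.
\end{lemma}

\begin{theorem}\label{pfister}
Let $q$ be a form of dimension sixteen in $I^3K$. If $q$ is of transfer type, then $\Pf(q)\le14$. In particular $\Pf(q_{K'})\le14$ for some extension $K'/K$ of odd degree at most $135$. In all cases,
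$$\Pf(q)\le14\cdot135^{10/3}<2\cdot10^8.$$
\end{theorem}

\begin{proof}
Suppose that $q$ is of transfer type. As in the proof of Theorem \ref{recipe}, write $q=s_*(x\varphi_0)$, where $\varphi_0=\qf{1,f_2,\ldots,f_8}$ has determinant one and $s_*\varphi_0$ is Witt equivalent to a fourteen-dimensional form in $I^3K$. Theorem \ref{rost} and Lemma \ref{pfquad} give $\Pf(s_*\varphi_0)\le3$. In the Witt ring of $L$ we have $\varphi_0=\gamma_1+\gamma_2+\gamma_3$, with
$$\gamma_1=\qf{1,f_2,f_3,f_2f_3},\qquad\gamma_2=\qf{f_4,f_5,f_6,f_4f_5f_6},\qquad\gamma_3=\qf{f_7,f_8,-f_2f_3,-f_4f_5f_6}.$$
The first is a $2$-fold Pfister form. The other two have determinant one, so they are scalar multiples of such forms. Now
$$q=s_*\varphi_0-\sum_{i=1}^3s_*(\pf{x}\otimes\gamma_i),$$
and Lemma \ref{pfquad} gives $\Pf(q)\le3+3+4+4=14$.

In general, let $K'$ be given by Theorem \ref{main}. It is a simple extension of odd degree, so there is a linear form $r:K'\to K$ with $r_*\qf{1}=\qf{1}$ in the Witt ring \cite[Ch.~VII, \S 2]{lam}. Then $q=r_*(q_{K'})$ in the Witt ring, and Lemma \ref{pfgen} applies to each of the fourteen terms of $q_{K'}$.
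\end{proof}

\section{Higher dimensions}\label{sechigh}

Theorem \ref{main} depends on the existence of $E_8$, and it has no analogue in higher dimensions.

\begin{theorem}\label{higher}
Let $k$ be a field and $n$ a positive multiple of four. The following are equivalent.
\begin{enumerate}
\item For every extension $K/k$, every form of dimension $n$ in $I^3K$ becomes of transfer type over some extension of $K$ of odd degree.
\item $n\le16$.
\end{enumerate}
\end{theorem}

We will use Karpenko's incompressibility theorem \cite{karp00,km}. Let $D$ be a central division algebra over a field $F$, of degree a power of two. Let $X$ be its Severi--Brauer variety, and $K'$ an extension of $F(X)$ of odd degree. Then every subfield of $K'$ that contains $F$ and splits $D$ has transcendence degree at least $\dim X$ over $F$.

\begin{proof}
That (2) implies (1) is the content of Proposition \ref{toy} and Theorem \ref{main}. Suppose that $n=2m$, with $m\ge10$ even. Let $F=k(a_1,\ldots,a_{n-1})$ be a purely transcendental extension, and consider
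$$q_0=\qf{a_1,\ldots,a_{n-1},a_1\cdots a_{n-1}}\in I^2F.$$
Its Clifford invariant is represented by the even Clifford algebra $D$ of the generic form $\qf{a_1,\ldots,a_{n-1}}$. This is a division algebra of degree $2^{m-1}$. Let $X$ be its Severi--Brauer variety and put $K=F(X)$. Then $q_0$ lies in $I^3$ over $K$.

Assume that $q_0\simeq s_*\varphi$ over an extension $K'/K$ of odd degree, where $\varphi$ has trivial discriminant over $K'[\sqrt\lambda]$. Write $\varphi=\qf{f_1,\ldots,f_{m-1},f_1\cdots f_{m-1}}$, with $f_i=u_i+v_i\delta$ and $u_i,v_i\in K'$. We construct three subfields of $K'$.

First let $K_0=k(\lambda,u_i,v_i)$, so that $\trdeg_kK_0\le2m-1$. The same diagonalization defines a form $\varphi_0$ over $K_0[\sqrt\lambda]$, and we put $q_1=s_*\varphi_0\in I^2K_0$. The class $c(\varphi_0)$ is represented by an algebra of degree $2^{m/2-1}$. So $c(q_1)=\cor c(\varphi_0)$ is represented by an algebra $B$ of degree $2^{m-2}$.

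Next, $K'$ splits $B$, so the Severi--Brauer variety of $B$ has a $K'$-point. Its residue field is a subfield $K_1\supset K_0$ of $K'$ that splits $B$, with $\trdeg_{K_0}K_1\le2^{m-2}-1$.

Finally, over the compositum $FK_1$, the isometries between $q_0$ and $q_1$ form a variety of dimension $m(2m-1)$. It has a $K'$-point; let $K_2\subset K'$ be the residue field. Over $K_2$ we have $c(q_0)=c(q_1)=0$, so $K_2$ splits $D$. Karpenko's theorem gives
$$2^{m-1}-1\le\trdeg_FK_2\le(2m-1)+(2^{m-2}-1)+m(2m-1).$$
This means that $2^{m-2}\le2m^2+m-1$, which is false for $m\ge10$.
\end{proof}

\section{Appendix: Transfers of Pfister forms}

We use Scharlau's reciprocity law \cite[Ch.~6, \S 3]{scharlau}. For a monic irreducible polynomial $p\in K[t]$ of degree $d$, let $\partial_p$ be the second residue map with respect to the uniformizer $p$. Let $s_p:K[t]/(p)\to K$ be the linear form with $s_p(t^{d-1})=1$ and $s_p(t^i)=0$ for $i<d-1$. Let $\partial_\infty$ be the second residue map with respect to $1/t$. Then, for every form $\Omega$ over $K(t)$,
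\begin{equation}\label{reciprocity}
\sum_ps_{p*}\partial_p\Omega=\partial_\infty\Omega .
\end{equation}
We apply this to forms $\Omega=e\pf{a_0,a_1,a_2,a_3}$. At a given place there are three possibilities.
\begin{enumerate}
\item[(a)] Some $a_i$ has odd valuation. Using $\pf{a,a'}\simeq\pf{a,-aa'}$, we may assume that only one of them has. The residue is then a scalar multiple of a $3$-fold Pfister form.
\item[(b)] All the $a_i$ have even valuation, and $e$ has odd valuation. The residue is a scalar multiple of a $4$-fold Pfister form, hence a sum of two forms as in (a).
\item[(c)] All five valuations are even, and the residue is zero.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{pfquad}]
If $L$ is split, both transfers are sums of two scalar multiples of $3$-fold Pfister forms. So let $L=K[t]/(p)$ be a field, with $p=t^2-\lambda$; then $s=s_p$. Represent $e$ and the entries of $\pi=\pf{a_1,a_2,a_3}$ by polynomials of degree at most one. If all the $a_i$ are constant, then $s_*(e\pi)=s_*\qf{e}\otimes\pi$, and two terms again suffice. So assume that $a_1$ has degree one.

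Let $t_0\in K$ be the root of $e$ if $e$ is not constant, and the root of $a_1$ otherwise. Put $u=p(t_0)\neq 0$ and
$$\Omega=e\pf{up,a_1,a_2,a_3}.$$
The residue at $p$ is $-ue\pi$. The residue at $t_0$ vanishes, because $up$ is a square in the completion at $t_0$. The only other places that can contribute are the roots of the $a_i$ different from $t_0$, and $\infty$. They are rational and of type (a). There are at most four of them, and at most three if $e$ is constant. We conclude by \eqref{reciprocity}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pfgen}]
We use induction on $d$, the case $d=1$ being clear. Let $d\ge2$, and write $E=K[t]/(p)$. Any two nonzero linear forms on $E$ differ by a multiplication, so we may assume that $r=s_p$.

A dimension count shows that every element of $E^*$ is a quotient $f/g$ of nonzero polynomials with $\deg f\le d/2$ and $\deg g\le(d-1)/2$. Modulo squares, this element equals $fg$. So we can write $\gamma=e\pf{a_1,a_2,a_3}$, where $e$ and the $a_i$ are polynomials of degree at most $d-1$ whose irreducible factors have degree at most $d/2$. Put
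$$\Omega=e\pf{p,a_1,a_2,a_3}.$$
The residue at $p$ is $-\gamma$. The residue at $\infty$ has Pfister number at most two. The other places that contribute have degree at most $d/2$. Those of type (a) divide $a_1a_2a_3$, so their degrees add up to at most $3(d-1)$. Those of type (b) divide $e$, so their degrees add up to at most $d-1$, and each of them contributes two terms. By \eqref{reciprocity} and the induction hypothesis,
$$\Pf(r_*\gamma)\le2+5(d-1)(d/2)^{7/3}\le2+(d-1)d^{7/3}\le d^{10/3},$$
since $2^{7/3}>5$.
\end{proof}

\begin{thebibliography}{KMRT}

\bibitem[Ar]{arason} J. K. Arason, \emph{Cohomologische Invarianten quadratischer Formen}, J. Algebra \textbf{36} (1975), 448--491.

\bibitem[BT]{bt} H. Bass, J. Tate, \emph{The Milnor ring of a global field}, in Algebraic $K$-theory II, Lecture Notes in Math. \textbf{342}, Springer, 1973, 349--446.

\bibitem[BRV]{brv} P. Brosnan, Z. Reichstein, A. Vistoli, \emph{Essential dimension, spinor groups, and quadratic forms}, Ann. of Math. \textbf{171} (2010), 533--544.

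\bibitem[CM]{cm} V. Chernousov, A. Merkurjev, \emph{Essential dimension of spinor and Clifford groups}, Algebra Number Theory \textbf{8} (2014), 457--472.

\bibitem[EL]{el} R. Elman, T. Y. Lam, \emph{Quadratic forms under algebraic extensions}, Math. Ann. \textbf{219} (1976), 21--42.

\bibitem[Ga1]{gar} S. Garibaldi, \emph{Cohomological invariants: exceptional groups and spin groups}, Mem. Amer. Math. Soc. \textbf{200} (2009), no. 937.

\bibitem[Ga2]{gar16} S. Garibaldi, \emph{Orthogonal involutions on algebras of degree 16 and the Killing form of $E_8$}, Contemp. Math. \textbf{493} (2009), 131--162.

\bibitem[GG]{gg} S. Garibaldi, R. M. Guralnick, \emph{Spinors and essential dimension}, Compos. Math. \textbf{153} (2017), 535--556.

\bibitem[HT]{ht} D. W. Hoffmann, J.-P. Tignol, \emph{On 14-dimensional quadratic forms in $I^3$, 8-dimensional forms in $I^2$, and the common value property}, Doc. Math. \textbf{3} (1998), 189--214.

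\bibitem[Ka1]{karp00} N. A. Karpenko, \emph{On anisotropy of orthogonal involutions}, J. Ramanujan Math. Soc. \textbf{15} (2000), 1--22.

\bibitem[Ka2]{karp16} N. A. Karpenko, \emph{Around 16-dimensional quadratic forms in $I^3_q$}, Math. Z. \textbf{285} (2017), 433--444.

\bibitem[KM]{km} N. A. Karpenko, A. S. Merkurjev, \emph{Canonical $p$-dimension of algebraic groups}, Adv. Math. \textbf{205} (2006), 410--433.

\bibitem[KMRT]{kmrt} M.-A. Knus, A. Merkurjev, M. Rost, J.-P. Tignol, \emph{The book of involutions}, AMS Colloquium Publications \textbf{44}, 1998.

\bibitem[La]{lam} T. Y. Lam, \emph{Introduction to quadratic forms over fields}, Graduate Studies in Mathematics \textbf{67}, AMS, 2005.

\bibitem[Me1]{merk81} A. S. Merkurjev, \emph{On the norm residue symbol of degree 2}, Dokl. Akad. Nauk SSSR \textbf{261} (1981), 542--547.

\bibitem[Me2]{merk19} A. S. Merkurjev, \emph{Rationality problem for classifying spaces of spinor groups}, Proc. Steklov Inst. Math. \textbf{307} (2019), 115--124.

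\bibitem[Pf]{pfister} A. Pfister, \emph{Quadratische Formen in beliebigen K\"orpern}, Invent. Math. \textbf{1} (1966), 116--132.

\bibitem[RS]{rs} Z. Reichstein, F. Scavia, \emph{The Noether problem for spinor groups of small rank}, arXiv:1906.03278.

\bibitem[Ro]{rost} M. Rost, \emph{On 14-dimensional quadratic forms, their spinors, and the difference of two octonion algebras}, unpublished note, 1999.

\bibitem[Sc]{scharlau} W. Scharlau, \emph{Quadratic and Hermitian forms}, Grundlehren Math. Wiss. \textbf{270}, Springer, 1985.

\bibitem[St]{steinberg} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Th]{thorne} J. A. Thorne, \emph{Vinberg's representations and arithmetic invariant theory}, Algebra Number Theory \textbf{7} (2013), 2331--2368.

\bibitem[Vi]{vinberg} \`E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR-Izv. \textbf{10} (1976), 463--495.

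\end{thebibliography}

\end{document}
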